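\documentclass{amsproc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}
\title[Decomposing Sidon sets]{Sidon sets are finite unions of quasi-independent sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pisier showed that a set is Sidon exactly when it is proportionally quasi-independent. Hare and Yang later showed that Sidon sets in torsion-free groups are proportionally $n$-degree independent and proportionally Sidon with constant close to one. We replace `proportionally' by `a finite union of' in all three statements. In particular, every Sidon set in every discrete abelian group is a finite union of quasi-independent sets, which solves Pisier's decomposition problem. The number of quasi-independent pieces is optimal up to an absolute constant factor. We also determine the groups in which the decomposition into sets with small Sidon constants always exists.
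\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\Gamma$ is the discrete dual of a compact abelian group $G$. A set $E\subseteq\Gamma$ is Sidon if the supremum norm of every trigonometric polynomial with frequencies in $E$ controls the $\ell^1$ norm of its coefficients, and the best constant in this inequality is the Sidon constant of $E$. The basic examples are the quasi-independent sets, which satisfy no non-trivial relation with exponents $0,\pm1$, and their finite unions.

It is an old question whether there are any other examples. Pisier \cite{P} proved that $E$ is Sidon if and only if each finite subset of $E$ contains a quasi-independent subset of proportional size, and the question is usually attached to his name. For the integers it was also raised by Alon and Erd\H{o}s \cite{AE}. The decomposition was obtained in groups of prime exponent by Malliavin-Brameret and Malliavin \cite{MM}, in groups of squarefree exponent by Bourgain \cite{Bo}, and recently in all groups of bounded exponent by Lewko \cite{Le}, who records that the case $\Gamma=\mathbb{Z}$ is open. In torsion-free groups, Hare and Yang \cite{HY} strengthened Pisier's theorem in another direction: the subsets of proportional size can be chosen $n$-degree independent, or with Sidon constant at most $1+\varepsilon$.

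In this paper we prove that every Sidon set, in any $\Gamma$, is a finite union of quasi-independent sets (Theorem \ref{qi}). If the proportion in Pisier's theorem is $1/k$, then $Ck$ sets suffice, with $C$ absolute. We then upgrade the theorem of Hare and Yang in the same way (Theorem \ref{main}). In a torsion-free group, a set with Sidon constant $S$ is a union of $CS^2n\log^3(2n)$ sets that are $n$-degree independent, and of $CS^2\varepsilon^{-1/2}\log^3(2/\varepsilon)$ sets with Sidon constant at most $1+\varepsilon$. None of the powers of $S$, $n$ and $1/\varepsilon$ can be lowered, even for the proportional statements.

Torsion can prevent a decomposition into sets with small constants. We show that such a decomposition exists for all Sidon sets and all $\varepsilon$ precisely when $\Gamma$ has only finitely many elements of each prime order (Theorem \ref{torsion}).

\section{Definitions and basic properties}

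We write $\Gamma$ multiplicatively, with identity $\one$. Integrals are taken against normalized Haar measure unless another measure is shown. The letter $C$ denotes an absolute constant that may change from line to line. General references are \cite{GH} and \cite{LR}.

\begin{definition}
A set $E\subseteq\Gamma$ is a \textbf{Sidon set} if there is a constant $S$ such that $\sum_\gamma|\widehat f(\gamma)|\le S\|f\|_\infty$ for all trigonometric polynomials $f$ with $\operatorname{supp}\widehat f\subseteq E$. The least such $S$ is the \textbf{Sidon constant} of $E$.
\end{definition}

For such $f$ we have Rudin's inequality \cite{Ru},
\begin{equation}\label{rudin}
\|f\|_p\le 2S\sqrt p\,\|f\|_2\qquad(p\ge2).
\end{equation}

\begin{definition}
An \textbf{$n$-relation} is a non-zero, finitely supported family $(m_\gamma)$ of integers with $|m_\gamma|\le n$ and $\prod\gamma^{m_\gamma}=\one$. A set $E$ is \textbf{$n$-free} if it contains the support of no $n$-relation. It is \textbf{$n$-degree independent} if every $n$-relation supported in $E$ has $\gamma^{m_\gamma}=\one$ for all $\gamma$, and \textbf{quasi-independent} if it is $1$-degree independent.
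\end{definition}

An $n$-free set is $n$-degree independent, and the converse holds when all elements have order greater than $n$. In particular, a subset of $\Gamma\setminus\{\one\}$ is quasi-independent if and only if it is $1$-free. Relations have finite support, so by compactness $E$ is a union of $N$ sets that are $n$-free as soon as each finite subset of $E$ is.

Quasi-independent sets are Sidon, with Sidon constant at most $C$, and finite unions of Sidon sets are Sidon by Drury's theorem \cite{Dr}. As in \cite{HY}, we say that $E$ has a property \textbf{proportionally} if, for some $\delta>0$, every finite $F\subseteq E$ has a subset of size at least $\delta|F|$ with that property. The results we improve are the following.

\begin{theorem}\label{known}
Let $E\subseteq\Gamma\setminus\{\one\}$.

(a) (Pisier \cite{P}) $E$ is Sidon if and only if it is proportionally quasi-independent.

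(b) (Hare and Yang \cite{HY}) If $\Gamma$ is torsion-free and $E$ is Sidon, then $E$ is proportionally $n$-degree independent for each $n$, and proportionally Sidon with constant at most $1+\varepsilon$ for each $\varepsilon>0$.
\end{theorem}

A finite union of sets with a hereditary property has that property proportionally, but the converse often fails. For instance, Ne\v{s}et\v{r}il, R\"odl and Sales \cite{NRS} constructed sets of integers that are proportionally $B_h$ but are not finite unions of $B_h$ sets. For Sidon sets in general groups, Bourgain \cite{Bo} showed that relations with exponents $0,\pm1$ and of bounded length can be removed by a finite partition. The difficulty is to remove relations of all lengths at once.

High degree independence gives small Sidon constants. The next lemma is the Riesz product argument of \cite{HY}, applied with Fej\'er's extremal polynomial.

\begin{lemma}\label{riesz}
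If $n\ge2$, an $n$-free set has Sidon constant at most $\sec(\pi/(n+1))$.
\end{lemma}

\begin{proof}
For $|z|=1$ let $p(z)$ be the multiple of $\left|\sum_{l=1}^n\sin(\pi l/(n+1))z^l\right|^2$ with mean one. Then $p\ge0$, $p$ has degree $n-1$, and $\widehat p(\pm1)=\cos(\pi/(n+1))$. Let $f=\sum_{\gamma\in F}a_\gamma\gamma$, where $F$ is finite and $n$-free and all $a_\gamma\ne0$. Put $u_\gamma=a_\gamma/|a_\gamma|$ and $P=\prod_{\gamma\in F}p(u_\gamma\gamma)\ge0$. Since $F$ is $n$-free, $\int P=1$ and $\int\gamma P=\widehat p(-1)\overline{u_\gamma}$ for $\gamma\in F$. Hence $\cos(\pi/(n+1))\sum|a_\gamma|=\int fP\le\|f\|_\infty$.
\end{proof}

\section{Decomposing Sidon sets in arbitrary groups}

In this section $\Gamma$ is any discrete abelian group. The decomposition has two stages. The first splits $E$ into pieces that carry few relations, using a correlation inequality and a combinatorial lemma. The second, Proposition \ref{key}, removes the remaining relations by a random recolouring.

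Call a probability measure $\mu$ on $G$ \textbf{ferromagnetic} if its density is $e^\Psi/\int e^\Psi$, where $\Psi=\sum_\gamma J_\gamma\re\gamma$ is a finite sum with all $J_\gamma\ge0$. Expanding the exponential shows that $\int e^\Psi\ge1$ and that $\widehat\mu(\gamma)=\int\re\gamma\,d\mu\in[0,1]$. Let $\mathcal P$ be the set of finite non-negative combinations of the functions $\re\gamma$. It contains $1$ and is closed under products.

Our first lemma is Ginibre's inequality \cite{Gi}. We include a proof that covers all $G$.

\begin{lemma}\label{ginibre}
If $\mu$ is ferromagnetic and $f,g\in\mathcal P$, then $\int fg\,d\mu\ge\int f\,d\mu\int g\,d\mu$. Moreover, each $\widehat\mu(\chi)$ is a non-decreasing function of each $J_\gamma$.
\end{lemma}

\begin{proof}
Embedding $\Gamma$ in a divisible group changes none of the integrals, so we may assume that each $\gamma$ has a square root $\tilde\gamma$. Then
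\begin{align*}
\re\gamma(x)+\re\gamma(y)&=2\re\tilde\gamma(xy)\,\re\tilde\gamma(xy^{-1}),\\
\re\gamma(x)-\re\gamma(y)&=-2\im\tilde\gamma(xy)\,\im\tilde\gamma(xy^{-1}).
\end{align*}
By bilinearity we may take $f$ and $g$ to be real parts of characters. The function
\[
(f(x)-f(y))(g(x)-g(y))e^{\Psi(x)+\Psi(y)}
\]
is then a uniformly convergent non-negative combination of functions $F(xy)F(xy^{-1})$, with $F$ a real trigonometric polynomial. Each of these has integral $\sum_{\chi^2=\one}\widehat F(\chi)^2\ge0$ over $G\times G$, because $\widehat F(\chi)$ is real when $\chi^2=\one$. This proves the inequality. The derivative of $\widehat\mu(\chi)$ in $J_\gamma$ is the covariance of $\re\chi$ and $\re\gamma$ under $\mu$, so the second claim follows.
\end{proof}

As a consequence, ferromagnetic measures satisfy an $\ell^1$ version of Chang's lemma \cite{Ch}.

\begin{lemma}\label{chang}
Let $\mu$ be ferromagnetic with density at most $M$, and let $Q\subseteq\Gamma\setminus\{\one\}$ be finite and quasi-independent. Then $\sum_{\gamma\in Q}\widehat\mu(\gamma)\le2\log M$.
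\end{lemma}

\begin{proof}
By Lemma \ref{ginibre} and quasi-independence,
\[
\prod_{\gamma\in Q}(1+\widehat\mu(\gamma))\le\int\prod_{\gamma\in Q}(1+\re\gamma)\,d\mu\le M\int\prod_{\gamma\in Q}(1+\re\gamma)=M.
\]
Now use $\log(1+t)\ge t/2$ for $0\le t\le1$.
\end{proof}

The next lemma is purely combinatorial. Its proof is Haxell's argument for independent transversals \cite{Ha}, applied to an auxiliary infinite graph. The formulation was suggested by the topological colouring methods of \cite{AB} and \cite{ACK}.

\begin{lemma}\label{haxell}
Let $E$ be a finite set and $d>0$. Suppose that each $U\subseteq E$ is assigned a set $\cl(U)\subseteq E$, with $|\cl(U)|\le d|U|$ and with $\cl(U)\subseteq\cl(U')$ whenever $U\subseteq U'$. Then $E$ can be ordered, and coloured with $\lceil2d\rceil$ colours, so that no $\gamma$ belongs to $\cl(U)$ when $U$ is a set of earlier elements of the same colour as $\gamma$.
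\end{lemma}

\begin{proof}
We define \emph{tokens} recursively, in generations. A token is a triple $x=(\gamma,c,\mathcal U)$, where $\gamma\in E$, $c$ is a colour, $\mathcal U$ is a finite set of tokens of earlier generations, and $\gamma\notin\cl(\mathcal U_c)$. Here $\mathcal U_c$ is the set of first coordinates of the tokens in $\mathcal U$ that have colour $c$. Write $\pi(x)=\gamma$. Two tokens are \emph{linked} if one belongs to the third coordinate of the other. It suffices to find pairwise linked tokens, one over each element of $E$, since we can then order them by generation.

We use only the following property.

$(*)$ If $\emptyset\ne F\subseteq E$ and $|\mathcal U|\le2|F|-2$, then some token $x$ with $\pi(x)\in F$ is linked to every token in $\mathcal U$.

Indeed, some colour $c$ has $|\mathcal U_c|\le(|F|-1)/d$. We can then choose $\gamma\in F\setminus\cl(\mathcal U_c)$ and take $x=(\gamma,c,\mathcal U)$.

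Call a set $\mathcal M$ of tokens \emph{good} if it is pairwise linked and $\pi$ is injective on it. Let $D=\pi(\mathcal M)$ for a largest good set, and suppose that $\gamma_0\in E\setminus D$. A \emph{configuration} consists of a good set $\mathcal M$ with $\pi(\mathcal M)=D$ and tokens $x_1,\dots,x_t$, $t\ge0$, with the following properties for each $i$:
\begin{itemize}
\item the set $Y_i$ of tokens in $\mathcal M$ not linked to $x_i$ is non-empty;
\item $x_i$ is linked to $x_j$ and to all of $Y_j$, for every $j<i$;
\item $\pi(x_i)\in\{\gamma_0\}\cup\pi(Y_1\cup\dots\cup Y_{i-1})$.
\end{itemize}
The sets $Y_i$ are disjoint, so there are finitely many possible signatures $(|Y_1|,\dots,|Y_t|,\infty)$. Choose a configuration whose signature is lexicographically least. Put $Y=\bigcup Y_i$ and apply $(*)$ with $F=\{\gamma_0\}\cup\pi(Y)$ and $\mathcal U=Y\cup\{x_1,\dots,x_t\}$ to obtain a token $x_{t+1}$. It is linked to all of $\mathcal M$, since otherwise appending it would lower the signature.

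Let $s\le t+1$ be least such that, for some $\mathcal M'$, the token $x_s$ is linked to all of $\mathcal M'$ and $(\mathcal M';x_1,\dots,x_{s-1})$ is a configuration with the same sets $Y_1,\dots,Y_{s-1}$. By the maximality of $|D|$ we have $\pi(x_s)\ne\gamma_0$. Hence $\pi(x_s)=\pi(y)$ for some $y\in Y_i$ with $i<s$. Replace $y$ by $x_s$ in $\mathcal M'$. The new set is good, the sets $Y_1,\dots,Y_{i-1}$ are unchanged, and $Y_i$ becomes $Y_i\setminus\{y\}$. If the latter is empty, we contradict the choice of $s$. If not, $x_1,\dots,x_i$ give a configuration with a smaller signature. Thus $D=E$.
\end{proof}

For the second stage we need an entropy estimate. Write $\Ent$ for Shannon entropy, with natural logarithms, and put $\psi(\tau)=\min(\tau^{-1/2},\tau^{-2})$.

\begin{lemma}\label{entropy}
If $z$ is a random variable taking finitely many integer values and $\tau>0$, then
\[
\Ent(z)\le2\tau\,\E|z|+7\sqrt{\Prob(z\ne0)}\,\psi(\tau).
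\]
\end{lemma}

\begin{proof}
Let $p_l=\Prob(z=l)$ and $q=1-p_0$. The inequality $\log y\le y/2$ gives $p\log(e^{-x}/p)\le\sqrt{pe^{-x}}$. Taking $x=\tau|l|$ and using Cauchy--Schwarz,
\[
\sum_{l\ne0}p_l\log\frac1{p_l}\le\tau\,\E|z|+\sqrt q\left(\frac2{e^\tau-1}\right)^{1/2}.
\]
Also $p_0\log(1/p_0)\le q$. If $\tau\le1$, use $e^\tau-1\ge\tau$ and $q\le\sqrt q\,\tau^{-1/2}$. If $\tau\ge1$, use $e^\tau-1\ge\tau^4/24$ and $q\le\tau\,\E|z|$.
\end{proof}

\textbf{Notation}: For $\gamma\in\Gamma$ and finite $W\subseteq\Gamma$, let
\[
D_n(\gamma)=\sum_{1\le|l|\le n}\gamma^l,\qquad Z_n(W,\lambda)=\int\exp\Big(\lambda\sum_{\gamma\in W}D_n(\gamma)\Big).
\]
The function $D_n(\gamma)$ is real and bounded by $2n$. The power series of $Z_n(W,\lambda)$ in $\lambda$ has non-negative coefficients, so $Z_n$ is non-decreasing for $\lambda\ge0$. We fix the constants $A=257$ and $\eta=e^{-A}/2$.

The following proposition is the heart of the paper. Its proof colours at random and recolours part of any monochromatic relation, in the spirit of Moser and Tardos \cite{MT}. The local lemma is not available here, because an element may lie in arbitrarily many relations. We use instead that a product of relations is a relation. This lets us multiply together the relations met in many independent runs of the procedure.

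\begin{proposition}\label{key}
Let $n\in\mathbb N$ and $0<\lambda\le1/(2n)$. Suppose that
\begin{equation}\label{hyp}
Z_n(W,\lambda)\le\exp(\eta\lambda|W|)\quad\text{for all finite }W\subseteq E.
\end{equation}
Then $E$ is a union of at most $C\lambda^{-1}\log^2(1/\lambda)$ sets that are $n$-free.
\end{proposition}

\begin{proof}
We may assume that $E$ is finite. Put
\[
K=\lceil e^A/\lambda\rceil,\qquad r=16\lceil\log_2(16Kn^2)\rceil,
\]
and choose $L\in\mathbb N$ with $8^L>|E|$. We will colour $E$ with $Kr^2\le C\lambda^{-1}\log^2(1/\lambda)$ colours so that no $n$-relation has monochromatic support. Let $\Lambda=(r\mathbb Z)^2\setminus\{(0,0)\}$. Since $q=2^{-r/16}\le1/16$,
\begin{equation}\label{sum}
\sum_{(u,b)\in\Lambda}2^{-(|u|+|b|)/16}=\Big(\frac{1+q}{1-q}\Big)^2-1\le\frac12.
\end{equation}

\emph{Step 1: The procedure.} At any time each element of $E$ is waiting, coloured or discarded. Its \emph{count} is the number of times its colour has been erased. Initially all elements are waiting and have count $0$. Fix orderings of the elements and of the $n$-relations. At each time $s=1,\dots,L|E|$, provided some element is waiting, we do the following.

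\emph{Draw.} Let $\gamma$ be the first waiting element and $i$ its count. Let $p_s(\gamma,i)$ be the probability that $\gamma$ is drawn with count $i$ at one of the times $1,\dots,s$. This number depends only on the law of the procedure up to time $s-1$, so the definition is not circular. Let $j\ge0$ be the integer with
\[
2^{-j-1}<p_s(\gamma,i)\le2^{-j}.
\]
We say that the draw has \emph{type} $(i,j)$, and $\gamma$ keeps this type until its colour is erased. Choose a \emph{value} $c\in\{1,\dots,K\}$ uniformly and independently of the past, and give $\gamma$ the colour $(i\bmod r,\ j\bmod r,\ c)$.

\emph{Erase.} As long as there is an $n$-relation whose support is coloured with a single colour, treat the first such relation $m$ as follows. Let $|m|_\alpha$ be the number of elements of type $\alpha$ in its support. The \emph{leading type} of $m$ is the type $\alpha=(i,j)$ that maximizes $2^{j-4i}|m|_\alpha$, with ties broken by a fixed rule. Erase the colours of these $|m|_\alpha$ elements. Those whose count has now reached $L$ are discarded, and the others become waiting.

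Each pair $(\gamma,i)$ with $0\le i<L$ is drawn at most once. So at the end no element is waiting and no relation is monochromatic. It remains to show that, with positive probability, nothing is discarded.

\emph{Step 2: Bookkeeping.} For $i<L$ let $N_i$ be the expected number of draws with count $i$, and let $N_L$ be the expected number of discarded elements. Let $e_\alpha$ be the expected number of erasures of elements of type $\alpha$. Then $N_0=|E|$ and $N_{i+1}=\sum_je_{(i,j)}$. Only finitely many types occur.

The numbers $p_s(\gamma,i)$ are deterministic and non-decreasing in $s$. A draw of $\gamma$ of type $(i,j)$ can only occur while $p_s(\gamma,i)\le2^{-j}$, so
\begin{equation}\label{rare}
\Prob(\gamma\text{ has a draw of type }(i,j))\le2^{-j}.
\end{equation}
For $\alpha=(i,j)$, let $W_\alpha$ be the (non-random) set of $\gamma$ for which this probability is positive, and put $\rho_\alpha=2^{-j}|W_\alpha|$. If $\gamma\in W_{(i,j)}$, then $2^{-j}<2p_{L|E|}(\gamma,i)$. Summing a geometric series for each $\gamma$ gives
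\begin{equation}\label{mass}
\sum_j\rho_{(i,j)}\le4N_i.
\end{equation}

\emph{Step 3: Independent runs.} Fix a type $\alpha=(i,j)$ and a value $c$, and put $W=W_\alpha$ and $T=2^j$. We run the procedure $T$ times in succession, with the same numbers $p_s$, and supply the randomness as follows. For every type $\beta$ and every $\gamma$, prepare a list of $T$ independent uniform values, all lists being independent. The $t$-th draw of $\gamma$ of type $\beta$, counted through all the runs, takes the $t$-th value on this list. Every draw reads a fresh entry, so the runs are independent copies of the procedure.

Let $(\xi_{\gamma,t})_{t\le T}$ be the list for $\gamma$ and the type $\alpha$, and let $R_\gamma$ be the total number of draws of $\gamma$ of type $\alpha$. The event $\{R_\gamma\ge t\}$ is decided before $\xi_{\gamma,t}$ is read. With (\ref{rare}), this gives
\begin{equation}\label{poisson}
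\Prob(R_\gamma\ge t,\ \xi_{\gamma,t}=c)\le\frac1K\binom TtT^{-t}\le\frac1{K\,t!}.
\end{equation}

Call a relation treated in one of the runs \emph{marked} if its leading type is $\alpha$ and the third coordinate of its colour is $c$. Let $\ell_c$ be the expected total number of erasures caused by marked relations. If the colour from the $t$-th draw of $\gamma$ of type $\alpha$ is erased by a marked relation, let $x_{\gamma,t}$ be the exponent of $\gamma$ in that relation. Otherwise put $x_{\gamma,t}=0$. For $\beta\ne\alpha$, let $z_{\beta,\gamma}$ be the sum of the exponents of $\gamma$ in those marked relations in which it has type $\beta$. Every element of type $\alpha$ in a marked relation is erased by it, so multiplying all the marked relations gives
\begin{equation}\label{product}
\prod_{\gamma\in W}\prod_{t\le T}\gamma^{x_{\gamma,t}}=h,\qquad\text{where }h=\prod_{\beta\ne\alpha}\prod_{\gamma\in W_\beta}\gamma^{-z_{\beta,\gamma}}.
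\end{equation}
We claim that
\begin{equation}\label{claim}
A\ell_c\le\frac{3|W|}K+\Ent(h).
\end{equation}

Put $\lambda_t=e^A2^{-t}/K$, so that $\sum_{t\ge1}\lambda_t\le\lambda$. For $\chi\in\Gamma$ define
\[
\Phi_\chi=\sum_y\ \prod_{(\gamma,t):\,y_{\gamma,t}\ne0}K\lambda_t\,1_{\{\xi_{\gamma,t}=c\}},
\]
where the sum is over all $y\in\{0,\pm1,\dots,\pm n\}^{W\times\{1,\dots,T\}}$ with $\prod\gamma^{y_{\gamma,t}}=\chi$. Then $\E\Phi_\chi$ is the Fourier coefficient at $\chi$ of $\prod_{\gamma,t}(1+\lambda_tD_n(\gamma))$. Every factor of this product is non-negative, so (\ref{hyp}) and $\eta\lambda\le1/K$ give
\[
\E\Phi_\chi\le\int\prod_{\gamma,t}(1+\lambda_tD_n(\gamma))\le Z_n(W,\lambda)\le e^{|W|/K}.
\]
Let $\nu$ be the law of $h$ and put $X=\sum_\chi\nu(\chi)\Phi_\chi$. Then $\E X\le e^{|W|/K}$. On the other hand, (\ref{product}) shows that $y=x$ occurs in the sum defining $\Phi_h$, and $\xi_{\gamma,t}=c$ whenever $x_{\gamma,t}\ne0$. Therefore
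\[
X\ge\nu(h)\prod_{(\gamma,t):\,x_{\gamma,t}\ne0}e^A2^{-t}.
\]
Taking logarithms and applying Jensen's inequality,
\[
A\ell_c-(\log2)\,\E\sum_{(\gamma,t):\,x_{\gamma,t}\ne0}t-\Ent(h)\le\E\log X\le\frac{|W|}K.
\]
By (\ref{poisson}), the expectation on the left is at most $\frac{|W|}K\sum_t t/t!\le e|W|/K$. Since $e\log2<2$, this proves (\ref{claim}).

\emph{Step 4: The entropy of $h$.} For a type $\beta=(i',j')\ne\alpha$, write
\[
b=j'-j,\qquad u=b-4(i'-i),\qquad\delta=2^{-|u|/4-|b|/16},\qquad\tau=2^u\delta/n.
\]
If $\beta$ occurs in a marked relation, then $i'\equiv i$ and $j'\equiv j$ modulo $r$, so $(u,b)\in\Lambda$. From now on, sums over $\beta$ are restricted to types with $(u,b)\in\Lambda$. Note that either of $\alpha$ and $\beta$, together with $(u,b)$, determines the other.

By the definition of the leading type, every marked relation has $|m|_\beta\le2^{-u}|m|_\alpha$. Together with (\ref{rare}), this gives
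\[
\sum_\gamma\E|z_{\beta,\gamma}|\le n2^{-u}\ell_c,\qquad\Prob(z_{\beta,\gamma}\ne0)\le\min(1,2^{-b}).
\]
By subadditivity of entropy and Lemma \ref{entropy},
\[
\Ent(h)\le\sum_\beta\sum_{\gamma\in W_\beta}\Ent(z_{\beta,\gamma})\le2\ell_c\sum_\beta\delta+7\sum_\beta|W_\beta|\min(1,2^{-b/2})\psi(\tau).
\]
We have $\sum_\beta\delta\le1/2$ by (\ref{sum}). Insert this bound in (\ref{claim}), sum over the $K$ values of $c$, and note that $\sum_c\ell_c=2^je_\alpha$. Then multiply by $8^i2^{-j}$, using $2^{-j}|W_\beta|=2^b\rho_\beta$ and $8^i=8^{i'}2^{3(u-b)/4}$. The result is
\begin{equation}\label{kernel}
(A-1)8^ie_\alpha\le3\cdot8^i\rho_\alpha+\sum_\beta8^{i'}\rho_\beta\cdot7K\,2^{3u/4-|b|/4}\psi(\tau).
\end{equation}

Now $\psi(\tau)\le n^2\psi(2^u\delta)$, and
\[
\psi(2^u\delta)\le
\begin{cases}
(2^u\delta)^{-1/2}=2^{5|u|/8+|b|/32}&\text{if }u\le0,\\
(2^u\delta)^{-2}=2^{-3u/2+|b|/8}&\text{if }u>0.
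\end{cases}
\]
In both cases
\[
7K\,2^{3u/4-|b|/4}\psi(\tau)\le7Kn^2\,2^{-(|u|+|b|)/8}\le2^{-(|u|+|b|)/16},
\]
where the last step uses $|u|+|b|\ge r$ and the choice of $r$.

\emph{Step 5: Conclusion.} Sum (\ref{kernel}) over all $\alpha$. By (\ref{sum}) and (\ref{mass}),
\[
256\sum_{i=0}^{L-1}8^iN_{i+1}\le4\sum_{i,j}8^i\rho_{(i,j)}\le16\sum_{i=0}^{L-1}8^iN_i.
\]
Thus $\sum_{i=1}^L8^iN_i\le\frac12\sum_{i=0}^{L-1}8^iN_i$, and so $\sum_{i=1}^L8^iN_i\le N_0=|E|$. In particular $N_L\le8^{-L}|E|<1$, and with positive probability no element is discarded.
\end{proof}

We can now solve the decomposition problem.

\begin{theorem}\label{qi}
Let $\Gamma$ be any discrete abelian group. A set $E\subseteq\Gamma\setminus\{\one\}$ is Sidon if and only if it is a finite union of quasi-independent sets. More precisely:

(a) If every finite $F\subseteq E$ has a quasi-independent subset of size at least $|F|/k$, then $E$ is a union of at most $Ck$ quasi-independent sets.

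(b) If $E$ has Sidon constant $S$, then $E$ is a union of at most $CS^2$ quasi-independent sets.
\end{theorem}

\begin{proof}
Finite unions of quasi-independent sets are Sidon, so only (a) and (b) need proof. We may assume that $E$ is finite and non-empty, so that $k,S\ge1$. Put $\lambda=\eta/4$. For $U\subseteq E$, let $\mu_U$ be the ferromagnetic measure with $\Psi=2\lambda\sum_{\gamma\in U}\re\gamma$. Its density is at most $e^{2\lambda|U|}$. Define
\[
\cl(U)=\{\gamma\in E:\widehat{\mu_U}(\gamma)>\lambda\}.
\]
This set increases with $U$ by Lemma \ref{ginibre}, and $\cl(\emptyset)=\emptyset$.

In case (a), apply Lemma \ref{chang} to a largest quasi-independent subset $Q$ of $\cl(U)$. It gives $\lambda|Q|\le4\lambda|U|$, so $|\cl(U)|\le4k|U|$. In case (b), let $U\ne\emptyset$, $f=\sum_{\gamma\in\cl(U)}\gamma$ and $p=2|U|$. By (\ref{rudin}),
\[
\lambda|\cl(U)|\le\Big(\int|f|^p\,d\mu_U\Big)^{1/p}\le e^\lambda\|f\|_p\le2e^\lambda S\sqrt{2|U|\,|\cl(U)|},
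\]
so $|\cl(U)|\le CS^2|U|$.

Lemma \ref{haxell} now orders $E$ and splits it into at most $Ck$, respectively $CS^2$, colour classes. Let $W$ be a non-empty subset of one class, let $\gamma$ be its last element, and put $U=W\setminus\{\gamma\}$. Then $\widehat{\mu_U}(\gamma)\le\lambda$. By the convexity of the exponential function,
\[
\frac{Z_1(W,\lambda)}{Z_1(U,\lambda)}=\int e^{2\lambda\re\gamma}\,d\mu_U\le\cosh2\lambda+\lambda\sinh2\lambda\le e^{2\lambda^2}(1+2\lambda^2)\le e^{\eta\lambda}.
\]
By induction on $|W|$, each class satisfies (\ref{hyp}) with $n=1$. Since $\lambda$ is an absolute constant, Proposition \ref{key} splits each class into at most $C$ quasi-independent sets.
\end{proof}

\begin{remark}
A union of $k$ quasi-independent sets satisfies the hypothesis of (a). Hence, for every $E$, the least number of pieces and the least admissible $k$ agree up to an absolute factor. This is an analogue of the Rado--Horn theorem on linearly independent sets, which underlies \cite{MM} and \cite{Le}. For comparison, the bound in \cite{Le} for $(\mathbb Z/q\mathbb Z)^N$, with $q$ a prime power, is $\lceil k\log_2q\rceil$. Our constant $C$ is very large, but it does not depend on the group.
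\end{remark}

\section{Small Sidon constants in torsion-free groups}

We now assume that $\Gamma$ is torsion-free. By Theorem \ref{qi} it is enough to decompose quasi-independent sets. As in \cite{HY}, the point is that $\gamma\mapsto\gamma^l$ preserves the structure of such a set. The next lemma verifies (\ref{hyp}) for nearly the largest possible $\lambda$.

\begin{lemma}\label{moments}
Let $\Gamma$ be torsion-free and $n\in\mathbb N$. There is a number $k$ with $2n\le k\le Cn\log(2n)$ such that
\[
Z_n(W,\lambda)\le\exp(k\lambda^2|W|)
\]
for all finite quasi-independent $W\subseteq\Gamma\setminus\{\one\}$ and all $0\le\lambda\le1/k$.
\end{lemma}

\begin{proof}
For $B\ge1$ let $I=\frac1{2\pi}\int_{-\pi}^\pi e^{B\cos\theta}d\theta$, and write $e^{B\cos\theta}/I=\sum_lv_le^{il\theta}$. Then $v_0=1$ and $v_l=v_{-l}\ge0$. Put $M=\sum_lv_l=e^B/I$. Restricting the integral to $|\theta|\le B^{-1/2}$ shows that $M\le6\sqrt B$. Since $1-\cos\theta\ge2\theta^2/\pi^2$ on $[-\pi,\pi]$,
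\[
1-v_l\le\frac M{2\pi}\int_{-\infty}^\infty\frac{l^2\theta^2}2e^{-2B\theta^2/\pi^2}\,d\theta\le\frac{Cl^2}B.
\]
Take $B$ to be a large absolute multiple of $n^2$. Then $v_l\ge1/2$ for $|l|\le n$, and $n+1\le M\le Cn$. Put $\kappa=2M\log M$.

Let $V(\gamma)=e^{B\re\gamma}/I=\sum_lv_l\gamma^l$ and $F=\sum_{\gamma\in W}V(\gamma)$. For an integer $p\ge0$, the power $F^p$ is a sum of products $P=V(\gamma_1)\cdots V(\gamma_p)$. Each such product has $\int P\ge1$, so $P/\int P$ is the density of a ferromagnetic measure $\mu$ and is at most $M^p$. As $\Gamma$ is torsion-free, for each $l\ne0$ the characters $\gamma^l$, $\gamma\in W$, are distinct, non-trivial and quasi-independent. Lemma \ref{chang} therefore gives
\[
\int F\,d\mu=|W|+\sum_{l\ne0}v_l\sum_{\gamma\in W}\widehat\mu(\gamma^l)\le|W|+\kappa p.
\]
Summing over the products $P$, we obtain $\int F^{p+1}\le(|W|+\kappa p)\int F^p$. Hence, for $0\le\kappa t\le1/2$,
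\[
\int e^{tF}\le\sum_{p\ge0}\frac{t^p}{p!}\prod_{i=0}^{p-1}(|W|+\kappa i)=(1-\kappa t)^{-|W|/\kappa}\le e^{(t+\kappa t^2)|W|}.
\]
The Fourier coefficients of $\sum_{\gamma\in W}D_n(\gamma)$ are non-negative and are at most those of $2(F-|W|)$. Expanding the exponentials gives
\[
Z_n(W,\lambda)\le\int e^{2\lambda(F-|W|)}\le e^{4\kappa\lambda^2|W|}\qquad(0\le\lambda\le1/(4\kappa)).
\]
So we may take $k=4\kappa$.
\end{proof}

Here is the promised strengthening of Theorem \ref{known}(b).

\begin{theorem}\label{main}
Let $\Gamma$ be torsion-free and $E\subseteq\Gamma\setminus\{\one\}$. The following are equivalent:
\begin{enumerate}
\item $E$ is Sidon;
\item for every $n\in\mathbb N$, $E$ is a finite union of $n$-degree independent sets;
\item for every $\varepsilon\in(0,1]$, $E$ is a finite union of sets with Sidon constant at most $1+\varepsilon$.
\end{enumerate}
If $E$ has Sidon constant $S$, then $CS^2n\log^3(2n)$ sets suffice in (2), and $CS^2\varepsilon^{-1/2}\log^3(2/\varepsilon)$ sets suffice in (3).
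\end{theorem}

\begin{proof}
Both (2) and (3) imply (1) by Drury's theorem. Suppose that $E$ has Sidon constant $S$. By Theorem \ref{qi} it is a union of at most $CS^2$ quasi-independent sets. By Lemma \ref{moments}, each of these satisfies (\ref{hyp}) with $\lambda=\eta/k\le1/(2n)$. Proposition \ref{key} splits each into at most $Ck\log^2k\le Cn\log^3(2n)$ sets that are $n$-free. This proves (2).

For (3), choose $2\le n\le C\varepsilon^{-1/2}$ with $\sec(\pi/(n+1))\le1+\varepsilon$ and apply Lemma \ref{riesz} to the same pieces.
\end{proof}

Apart from the logarithms, the dependence on each of $S$, $n$ and $\varepsilon$ is best possible, already in $\mathbb Z$.

\begin{proposition}\label{sharp}
Let $n$ be a sufficiently large integer.

(a) The set $\{1,\dots,n\}$ has Sidon constant at most $\sqrt n$, and its quasi-independent subsets have at most $C\log n$ elements.

(b) There is a quasi-independent set $E\subseteq\mathbb Z$, with $|E|\ge n/(C\log n)$, in which no two elements form an $n$-degree independent set.

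(c) For this $E$ and $\varepsilon=(n\lceil3\log_2n\rceil)^{-2}$, every subset with Sidon constant at most $1+\varepsilon$ has at most $C\sqrt\varepsilon\log^3(1/\varepsilon)|E|$ elements.
\end{proposition}

\begin{proof}
(a) The first claim follows from Cauchy--Schwarz. A quasi-independent subset of size $q$ has distinct subset sums, so $2^q\le qn+1$.

(b) Let $P$ be the product of the primes $p\le n$, and put $E=\{P/p:p\le n\text{ prime}\}$. If $\sum m_pP/p=0$, then $p$ divides $m_p$ for every $p$, so $E$ is quasi-independent. Any two elements satisfy the $n$-relation $p(P/p)-p'(P/p')=0$. The bound on $|E|$ is Chebyshev's.

(c) Take any $t=\lceil3\log_2n\rceil$ primes $p\le n$. Since $2^t>(t+1)(tn+1)$, two different subsets of them have the same size and the same sum. So there are $b_p\in\{0,\pm1\}$, not all zero, with $\sum b_p=\sum pb_p=0$. The integers $m_p=pb_p$ satisfy
\[
\sum m_p=0,\qquad\sum m_pP/p=0,\qquad2\le M:=\sum|m_p|\le tn.
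\]
Choose unimodular $u_p$ with $\prod u_p^{m_p}=-1$, and let $f(x)=\sum|m_p|u_pe^{ixP/p}$. Given $x$ and a unimodular $\zeta$, write $\zeta u_pe^{ixP/p}=e^{i\theta_p}$ with $|\theta_p|\le\pi$. Then $\sum m_p\theta_p\equiv\pi$ modulo $2\pi$, so $\sum|m_p|\theta_p^2\ge\pi^2/M$ by Cauchy--Schwarz. It follows that
\[
\re(\zeta f(x))=\sum|m_p|\cos\theta_p\le M-2/M.
\]
Thus any $t$ elements of $E$ have Sidon constant greater than $1+2/M^2>1+\varepsilon$. Finally, $t\le C\sqrt\varepsilon\log^3(1/\varepsilon)|E|$.
\end{proof}

\begin{remark}
We have not determined the correct powers of the logarithms in Theorem \ref{main}. Nor do our methods settle two related questions listed in \cite{HY}, namely whether every Sidon set is a finite union of $I_0$ sets, or of $\varepsilon$-Kronecker sets. In torsion-free groups, Theorem \ref{main} reduces both questions to $n$-degree independent sets, for any fixed $n$.
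\end{remark}

\section{Small Sidon constants in groups with torsion}

Theorem \ref{qi} needs no assumption on $\Gamma$, but Theorem \ref{main} does. For example, let $\gamma$ generate the first summand of $\mathbb Z_4\oplus\bigoplus_{i=1}^\infty\mathbb Z_2$ and let $\chi_i$ generate the others. The set $\{\gamma\chi_i\}$ is quasi-independent, but all its elements have the same non-trivial square. So no two of them form a $2$-degree independent set.

Hare and Yang \cite{HY} observed that their result on small constants fails in infinite groups of prime exponent, and proved it for $\bigoplus_i\mathbb Z_{p_i}$ with primes $p_i\to\infty$. We show that the obstruction they found is the only one, even for finite unions. Write $\Gamma[l]=\{\gamma\in\Gamma:\gamma^l=\one\}$.

\begin{theorem}\label{torsion}
The following are equivalent for a discrete abelian group $\Gamma$:
\begin{enumerate}
\item $\Gamma[p]$ is finite for every prime $p$;
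\item for every $\varepsilon>0$, every Sidon set in $\Gamma$ is a finite union of sets with Sidon constant at most $1+\varepsilon$;
\item for every $\varepsilon>0$, every Sidon set in $\Gamma$ is proportionally Sidon with constant at most $1+\varepsilon$.
\end{enumerate}
In such a group, every Sidon set is a finite union of $n$-degree independent sets for every $n$.
\end{theorem}

\begin{proof}
Assume (1). Since $|\Gamma[ll']|\le|\Gamma[l]|\,|\Gamma[l']|$, every $\Gamma[l]$ is finite. Fix $n\ge2$, put $M=\max_{l\le n}|\Gamma[l]|$, and let $E$ have Sidon constant $S$. Only finitely many elements of $E$ have order at most $n$. A singleton is $n$-degree independent and has Sidon constant one, so we may remove these elements.

Let $W\subseteq E$ be finite, and put $f=\sum_{\gamma\in W}\gamma$ and $F=\sum_{\gamma\in W}D_n(\gamma)$. Then $\int F=0$ and $F(x)=2\sum_{l=1}^n\re f(x^l)$. The map $x\mapsto x^l$ carries Haar measure to the Haar measure of a closed subgroup of index $|\Gamma[l]|\le M$. By (\ref{rudin}),
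\[
\|F\|_p\le B\sqrt p\quad(p\ge2),\qquad\text{where }B=4nS\sqrt{M|W|}.
\]
Jensen's inequality and the bound $(2q)!\ge q!\,q^q$ now give
\[
Z_n(W,\lambda)\le\iint e^{\lambda(F(x)-F(y))}\,dx\,dy\le\sum_{q\ge0}\frac{(2B\lambda)^{2q}(2q)^q}{(2q)!}\le e^{8B^2\lambda^2}.
\]
Hence (\ref{hyp}) holds with $\lambda=\eta/(128n^2MS^2)$, and $E$ is a finite union of $n$-free sets by Proposition \ref{key}. This proves the last assertion, and (2) follows from Lemma \ref{riesz} by taking $n$ large.

The pigeonhole principle shows that (2) implies (3). Finally, suppose that $\Gamma[p]$ is infinite, and let $E$ be a basis of it over $\mathbb Z_p$. Then $E$ is infinite and quasi-independent, hence Sidon. As in \cite{HY}, distinct $\gamma,\chi\in E$ satisfy $\|\gamma+e^{i\pi/p}\chi\|_\infty\le2\cos(\pi/(2p))$. So every subset of $E$ with more than one element has Sidon constant at least $\sec(\pi/(2p))>1$, and (3) fails.
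\end{proof}

\end{document}
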